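\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RG}{\R_{\mathcal G}}
\newcommand{\RGe}{\R_{\mathcal G,\exp}}

\title{Algebraic relations among the zeros of Bessel functions, uniformly in the order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Uniform Airy function expansions of Bessel functions are shown to be summable through the turning point. As a consequence, the zeros $j_{\nu,m}$ are the values at integer $m$ of a function of two real variables that is definable in an o-minimal structure. We then prove a theorem of Ax--Lindemann type in which the order varies: along algebraic curves in the order and the index, distinct zeros are algebraically independent, the only exception being the order $\frac12$. Together these results give a weak Manin--Mumford theorem for the whole Dirichlet spectrum of a disk, ball or circular sector. The zeros up to $H$, of all orders in an arithmetic progression, satisfy a given algebraic equation in only $\mathcal O(H^{\epsilon})$ nontrivial ways. This was previously known for a single fixed order.
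\end{abstract}

\section{Introduction}

This paper concerns the full array of positive zeros $j_{\nu,m}$ ($\nu\ge0$, $m=1,2,3,\ldots$) of the Bessel function $J_\nu(x)$, with neither the order nor the index bounded. The squares of the zeros of integer order are the Dirichlet eigenvalues of the unit disk. Other arithmetic progressions of orders give the spectra of balls and circular sectors. We show that these numbers satisfy almost no algebraic relations other than the trivial ones.

We begin with what is known. For fixed $\nu$ the large zeros are described by McMahon's expansion \cite[Eq.~10.21.19]{DLMF}. Olver \cite{Ol} treated both variables at once, obtaining from Airy function expansions a series
\begin{equation}\label{olver}
j_{\nu,m}\sim\nu\sum_{s=0}^{\infty}\frac{z_{m,s}}{\nu^{2s}}\qquad(\nu\to\infty)
\end{equation}
which is uniform in $m$. Dunster \cite{Du1} made its coefficients explicit, and in \cite{Du2} bounded the error after three terms. These results locate every zero very accurately, but an approximation cannot decide whether an exact relation between zeros holds.

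The classical result on exact relations is Siegel's proof of Bourget's hypothesis \cite{Si}, \cite[\S15.28]{Wa}: if $\nu\ge0$ is rational and $k$ is a positive integer, then $J_\nu$ and $J_{\nu+k}$ have no common positive zero. For general real orders coincidences do occur. For instance, by continuity $j_{\alpha,2}=j_{2\alpha,1}$ for some $\alpha>1$.

The closest work to ours is that of Binyamini, Kiro, Kozma and Pila \cite{BKKP}. They fix one order $\nu\neq\frac12$, and show that an algebraic variety $V$ contains at most $C(V,\nu,\epsilon)H^\epsilon$ maximal ``special'' families of zeros of $J_\nu$ of size at most $H$. For half-integer $\nu$ their bound is polylogarithmic. The proof follows the strategy of Pila and Zannier \cite{PZ}. It has two ingredients: the summability of Hankel's expansions, which gives definability in an o-minimal structure, and an Ax--Schanuel theorem, which comes from the differential equation in $x$.

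The spectrum of the disk up to $H^2$ involves about $H$ different orders, and neither ingredient is then sufficient. Hankel's expansions fail when $\nu$ is comparable with $x$, and Bessel's equation says nothing about derivatives with respect to $\nu$.

We overcome this in two steps. In Sections \ref{sec2} and \ref{sec3} we show that the Airy function expansions behind \eqref{olver} are summable, and deduce that the zeros are definable jointly in the order and the index (Theorem \ref{thm:def}). In Sections \ref{sec4} and \ref{sec5} we prove that the zeros are algebraically independent along algebraic curves on which the order is free to vary (Theorem \ref{thm:AL}). For this we show that a hypothetical relation would hold on infinitely many branches. O-minimality then joins these branches into a continuous family along which the orders stay fixed, and to this family the Ax--Schanuel theorem of \cite{BKKP} applies. The use of o-minimality to pass from many translates to a continuous family is modelled on Pila \cite{Pi}.

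The counting theorem is given in Section \ref{sec6} (Theorem \ref{thm:count}). It contains the $H^\epsilon$ bound of \cite{BKKP} for positive zeros, now with a constant independent of the order. We mention two consequences. Among the roughly $H^2/8$ distinct eigenvalues of the disk up to $H^2$, the equation
\begin{equation}\label{four}
\lambda_1+\lambda_2=\lambda_3+\lambda_4,\qquad\{\lambda_1,\lambda_2\}\ne\{\lambda_3,\lambda_4\},
\end{equation}
has $\mathcal O(H^\epsilon)$ solutions. Also, for a circular sector of any angle, all but $\mathcal O(H^\epsilon)$ of the eigenvalues up to $H^2$ are simple, uniformly in the angle.

As in \cite{BKKP}, the constants are not effective, and we obtain sparsity rather than finiteness. For the zeros of the derivatives we prove definability only.

\section{Airy function expansions in summable form}\label{sec2}

We identify $\C$ with $\R^2$, and use the following standard properties of o-minimal expansions of the real field \cite{vdD}. Derivatives and inverses of definable functions are definable. The finite members of a definable family of sets have bounded cardinality. Definable choice holds, and a definable function of one variable is piecewise $C^1$. Consequently the germs at $0^+$ of complex-valued definable functions form a differential field with constants $\C$.

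The structure we need is the field $\RG$ with multisummable series. Van den Dries and Speissegger \cite{DS} proved that $\RG$ and its expansion $\RGe$ by the real exponential function are o-minimal. The structure $\RG$ defines the restriction of any real analytic function to a compact box. It also defines the restriction to a small box $[0,\rho]^{1+N}$ of any sum
\begin{equation}\label{toug}
\sum_{p=0}^\infty f_p(\varepsilon,y),\qquad \sup|f_p|\le Cr^{-p}\quad(r>1),
\end{equation}
which is real for real arguments. Here $f_p$ is holomorphic for $y$ in a fixed polydisk about $0\in\C^N$ and for $\varepsilon$ in
\[
\{|\varepsilon|<R,\ |\arg\varepsilon|<\vartheta\}\cup\{|\varepsilon|<R/(p+1)\},
\]
where $R>0$ and $\vartheta>\frac12\pi$ are fixed \cite[\S2]{DS}.

Let $f(x,c)$ be holomorphic for large $|x|$, $|\arg x|\le\frac23\pi$ and $|c-c_0|<\delta$. We call $f$ \emph{summable} if there are holomorphic functions $a_n(c)$ and positive constants $C,\sigma,\sigma'$ such that
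\begin{equation}\label{summ}
|a_n(c)|\le C\Big(\frac{n}{e\sigma}\Big)^n,\qquad
\Big|f(x,c)-\sum_{0\le n\le\sigma|x|}\frac{a_n(c)}{x^n}\Big|\le Ce^{-\sigma'|x|}.
\end{equation}
The next lemma is a version with parameters of a result of Tougeron \cite{To}.

\begin{lemma}\label{lem:sum}
A summable function is definable in $\RG$ on a set $|x|\ge R'$, $|\arg x|\le\eta$, $|c-c_0|\le\eta$, for some $R',\eta>0$.
\end{lemma}

\begin{proof}
Put $\varepsilon=1/x$. For all large $p$, extend $f$ to the part of the annulus $\sigma/(p+1)<|\varepsilon|<\sigma/p$ that lies outside the sector, by setting it equal there to $\sum_{n\le p}a_n\varepsilon^n$. The extension is bounded and piecewise holomorphic. By \eqref{summ} its jumps in the $p$th annulus are $\mathcal O(r^{-p})$ for some $r>1$. They lie on curves of length $\mathcal O(1/p)$ in $|\arg\varepsilon|\ge\frac23\pi$.

Cauchy's formula expresses $f$ as a function holomorphic at $\varepsilon=0$, plus the sum of the Cauchy integrals of these jumps. The $p$th integral is holomorphic and $\mathcal O(r^{-p})$ on $\{|\arg\varepsilon|<\frac35\pi\}\cup\{|\varepsilon|<\sigma/(2p+2)\}$, since this set is at distance at least a constant times $1/p$ from the curves. Now replace $\varepsilon$ by $\varepsilon e^{iy_1}$ and $c$ by $c_0+y_2+iy_3$, with $y\in\C^3$ small. The real and imaginary parts of $f$, for real $\varepsilon$ and $y$, are then of the form \eqref{toug}.
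\end{proof}

We apply this to the Hankel functions, with $x$ as the large parameter and $\nu=cx$. The oscillatory region $0\le\nu\le x$ becomes the compact interval $0\le c\le1$, and the turning point is $c=1$. From \cite[Eq.~10.9.18]{DLMF}
\begin{equation}\label{somm}
H^{(1,2)}_{cx}(x)=\pm\frac1{\pi i}\int_{-\infty}^{\infty\pm\pi i}e^{x\phi(t,c)}\,dt,\qquad \phi(t,c)=\sinh t-ct .
\end{equation}
Fix $c_0\in[0,1]$, and put $t_0=i\arccos c_0$ and $\phi_0=\phi(t_0,c_0)\in i\R$. Write $t=a+ib$ and $b(a)=\arccos(c_0a/\sinh a)$. The domains
\[
\Omega_0=\{a<0,\ |b|<b(a)\},\qquad \Omega_{\pm1}=\{a>0,\ b(a)<\pm b<2\pi-b(a)\}
\]
are components of the set where $\Re\phi(t,c_0)<0$. They contain no saddle points, since all of these are on the imaginary axis. Thus $\phi(\cdot,c_0)$ maps each of them properly, and hence conformally, onto the left half plane. The point $t_0$ is on the boundary of $\Omega_0$ and $\Omega_1$, and when $c_0=1$ it is also on that of $\Omega_{-1}$.

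For $\psi\in\{0,\pm\frac13\pi\}$ let $L_k\subset\Omega_k$ be the path from $t_0$ on which $\phi(t,c_0)=\phi_0-se^{-i\psi}$, $s>0$. On rotating the ray of integration in the $\phi$ plane, we see that for $|\arg x-\psi|\le\frac13\pi$ the contour for $H^{(1)}$ may be taken to be $L_1-L_0$. When $c_0=1$, that for $H^{(2)}$ may be taken to be $L_{-1}-L_0$. The three values of $\psi$ cover $|\arg x|\le\frac23\pi$. On these paths $|t|\le C(1+s)$, and so for $|c-c_0|\le\delta$
\begin{equation}\label{tail}
|e^{x\phi(t,c)}|\le|e^{x\phi_0}|\exp\{-\tfrac12|x|s+C\delta|x|(1+s)\}.
\end{equation}
We write $\mathcal O_*$ for a term that is $\mathcal O(|e^{x\phi_0}|e^{-\sigma_1|x|})$, where $\sigma_1>0$ is independent of $\delta$ for all sufficiently small $\delta$.

Near $(t_0,c_0)$ there is a holomorphic change of variable $t\mapsto u$, with $u(t_0,c_0)=0$, under which $\phi$ becomes
\[
\Phi(u,c)=i\xi(c)-u^2\quad(c_0<1),\qquad \Phi(u,c)=\tfrac13u^3-\zeta(c)u\quad(c_0=1).
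\]
Here $\xi(c)=(1-c^2)^{1/2}-c\arccos c$. The cubic form is that of Chester, Friedman and Ursell \cite{CFU}. In it $\zeta(1)=0$, and $\zeta(c)\le0$ for real $c\le1$.

Fix $\rho>0$ such that $g_0=dt/du$ is holomorphic for $|u|\le2\rho$ and $c$ near $c_0$. When $c=c_0$ the paths $L_k$ are rays in the $u$ plane. By \eqref{tail}, with an error $\mathcal O_*$, we may therefore replace each contour by the two corresponding radii of the disk $|u|\le\rho$. On these radii $|e^{x\Phi}|\le|e^{x\phi_0}|e^{C\delta|x|}$.

We now integrate by parts, following Bleistein \cite{Bl}. Define
\[
g_n=r_n+\Phi_u h_n,\qquad g_{n+1}=-\partial h_n/\partial u,
\]
where $r_n$ is a polynomial in $u$ of degree less than that of $\Phi_u$. For small $\delta$ the zeros of $\Phi_u$ lie in $|u|\le\frac12\rho$. The division is then bounded in the supremum norm, uniformly on all disks with radii between $\rho$ and $2\rho$. Cauchy's estimate on $n$ nested disks shows that $g_n$, $r_n$ and $h_n$ are at most $C(Cn)^n$ on $|u|\le\rho$, with $C$ independent of $\delta$.

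Choose $\sigma>0$ so small that these bounds, divided by $|x|^n$, are $\mathcal O(e^{-n})$ for $n\le\sigma|x|+1$. Then the sum of the boundary terms is $\mathcal O_*$. So is the final remainder, and so is the error made in extending the radii to infinite rays. Hence
\begin{equation}\label{blei}
\int_{L_k-L_0}e^{x\phi}\,dt=\sum_{0\le n\le\sigma|x|}x^{-n}\int e^{x\Phi}r_n(u,c)\,du+\mathcal O_* .
\end{equation}
With the notation $\mathcal A_\pm=\mathrm{Ai}\mp i\,\mathrm{Bi}$, we arrive at the following.

\begin{theorem}\label{thm:airy}
If $0\le c_0<1$, then
\begin{equation}\label{debye}
H^{(1)}_{cx}(x)=x^{-1/2}e^{ix\xi(c)}A(x,c),
\end{equation}
where $A$ is summable near $c_0$. If $c_0=1$, then with $y=x^{2/3}\zeta(c)$
\begin{equation}\label{airy}
H^{(1,2)}_{cx}(x)=x^{-1/3}A(x,c)\mathcal A_\pm(y)+x^{-2/3}B(x,c)\mathcal A_\pm'(y),
\end{equation}
where $A$ and $B$ are summable near $c_0$. In both cases the leading coefficient of $A$ does not vanish at $c_0$.
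\end{theorem}

\begin{proof}
Define $A$ by \eqref{debye}. The integrals on the right of \eqref{blei} are Gaussian, and $|e^{x\phi_0-ix\xi(c)}|\le e^{C\delta|x|}$. This gives \eqref{summ} when $\delta$ is small.

For $c_0=1$, define $A$ and $B$ by the two equations \eqref{airy}, as in \cite[\S2]{Du1}. We have $\phi_0=0$, and by \cite[Eqs.~9.5.4 and 9.5.5]{DLMF} the integrals of $e^{x\Phi}$ and $ue^{x\Phi}$ are $\pm\pi ix^{-1/3}\mathcal A_\pm(y)$ and $\mp\pi ix^{-2/3}\mathcal A'_\pm(y)$. So \eqref{blei} says that \eqref{airy} holds, up to $\mathcal O_*$, when $A$ and $B$ are replaced by truncated series as in \eqref{summ}. The Wronskian of $\mathcal A_+$ and $\mathcal A_-$ is a nonzero constant, and these functions and their derivatives are $\mathcal O(e^{C\delta|x|})$. On solving the two equations we obtain \eqref{summ} for small $\delta$.

In each case the leading coefficient of $A$ at $c_0$ is a nonzero multiple of $g_0(0,c_0)$.
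\end{proof}

\section{Zeros of Bessel functions}\label{sec3}

For $\nu\ge0$ and $x>0$ write $H_\nu^{(1)}(x)=M_\nu(x)e^{i\theta_\nu(x)}$, where $M_\nu>0$ and $\theta_\nu$ increases from $-\frac12\pi$ to $\infty$ \cite[\S10.18]{DLMF}. Following Elbert and Laforgia \cite{EL}, we make the index continuous by defining $j(\nu,\kappa)$ for $\kappa>0$ through
\begin{equation}\label{rank}
\theta_\nu\big(j(\nu,\kappa)\big)=(\kappa-\tfrac12)\pi .
\end{equation}
Thus $j(\nu,m)=j_{\nu,m}$, and $j(\nu,m-\frac12)$ is the $m$th positive zero of $Y_\nu$. In general $j(\nu,\kappa)$ is a zero of
\begin{equation}\label{cyl}
\mathscr C(\nu,\kappa;x)=J_\nu(x)\cos\pi\kappa+Y_\nu(x)\sin\pi\kappa
=\tfrac12\big\{e^{-\pi i\kappa}H^{(1)}_\nu(x)+e^{\pi i\kappa}H^{(2)}_\nu(x)\big\}.
\end{equation}

\begin{theorem}\label{thm:def}
As functions of $(\nu,x)$, $M_\nu(x)$ and $\theta_\nu(x)$ are definable in $\RG$ on the set $\nu\ge0$, $x\ge\max(\nu,\frac12)$. The function $j(\nu,\kappa)$ is definable in $\RG$ on the set $\nu\ge0$, $\kappa\ge\frac12$.
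\end{theorem}

\begin{proof}
Where $x$ is bounded, $M$ and $\theta$ are restrictions of analytic functions. By compactness it remains to consider large $x$, with $c=\nu/x$ near a given $c_0\in[0,1]$.

Let $c_0<1$. By Lemma \ref{lem:sum} the function $A$ in \eqref{debye} is definable. It is close to a nonzero constant, and so its modulus and a continuous branch of its argument are definable. Then $M=x^{-1/2}|A|$, and $\theta$ differs from $x\xi(c)+\arg A$ by a constant.

In particular this deals with the order $\frac13$ for large $x$. Since
\[
\mathcal A_+(-y)=(y/3)^{1/2}e^{\pi i/6}H^{(1)}_{1/3}(\tfrac23y^{3/2})\qquad(y>0),
\]
the modulus and phase of $\mathcal A_+$ are definable on $(-\infty,0]$. Hence so is $\mathcal A_+'/\mathcal A_+$.

Now let $c_0=1$, and write \eqref{airy} as
\[
H^{(1)}_{cx}(x)=x^{-1/3}\mathcal A_+(y)\big\{A+x^{-1/3}B\,\mathcal A_+'(y)/\mathcal A_+(y)\big\},\qquad y\le0 .
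\]
The second term in the braces is $\mathcal O(x^{-1/3}+|\zeta|^{1/2})$. So the expression in braces is definable and close to a nonzero constant, and we conclude as before.

Finally, $j(\nu,\kappa)\ge\max(\nu,\frac12)$ for $\kappa\ge\frac12$ \cite[\S10.21]{DLMF}, and the last assertion follows from \eqref{rank}.
\end{proof}

We shall also need bounded complex orders.

\begin{lemma}\label{lem:complex}
For any $C_0>0$, the functions $e^{-ix}H^{(1)}_\nu(x)$ and $e^{ix}H^{(2)}_\nu(x)$ are definable in $\RG$ on the complex set $|\nu|\le C_0$, $\Re x\ge1$, $|\Im x|\le C_0$.
\end{lemma}

\begin{proof}
For large $x$ use \eqref{debye} with $c_0=0$. The quantity $x\xi(c)-x=\nu\{\xi(c)-1\}/c$ is analytic in $(\nu,c)$ and bounded, so its exponential is definable. The result for $H^{(2)}$ follows by conjugation.
\end{proof}

\subsection{Zeros of the derivatives}

We have $H_\nu^{(1)\prime}=(M_\nu'+iM_\nu\theta_\nu')e^{i\theta_\nu}$, and the first factor lies in the upper half plane. The modulus and phase of $H^{(1)\prime}_\nu$ are therefore definable on the set in Theorem \ref{thm:def}. The phase is increasing there, so the zeros of $J_\nu'$ and $Y_\nu'$ in that set are also interpolated by a definable function of the order and the index. No separate analysis at the turning point is required.

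\section{Analytic continuation of the zeros}\label{sec4}

By an \emph{algebraic arc} we mean a pair $(\nu(t),\kappa(t))$ of real analytic algebraic functions on an open interval, not both constant, with $\nu\ge0$ and $\kappa>0$. We put $x(t)=j(\nu(t),\kappa(t))$. After shrinking the interval, we may regard it as lying in a smooth connected affine complex curve $S$ on which $t$, $\nu$ and $\kappa$ are regular functions. For $z\in S$ and $w\in\C$ let
\[
U(z,w)=\mathscr C\big(\nu(z),\kappa(z);e^w\big).
\]
This function is holomorphic, and for each $z$ it is a nontrivial solution of $U_{ww}+(e^{2w}-\nu^2)U=0$. Its zeros in $w$ are therefore simple. So $U=0$ is a closed curve in $S\times\C$ whose projection to $S$ is locally biholomorphic. Let $Z$ be the component of this curve that contains the graph of $\ln x(t)$.

We first record a form of a theorem of Julia \cite{Ju}.

\begin{lemma}\label{lem:julia}
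Let $\Sigma$ be a connected Riemann surface, and let $U_1,\ldots,U_n$ be holomorphic on $\Sigma\times\C$, with only simple zeros in the second variable. Then each component of the set $\{(z,w_1,\ldots,w_n):U_r(z,w_r)=0\text{ for all }r\}$ projects onto an open dense subset of $\Sigma$.
\end{lemma}

\begin{proof}
The image is open. Suppose it is not dense. Then there is an arbitrarily small closed coordinate disk $D$, centered at a fixed point, whose interior meets the image and contains a neighborhood of a point $z'$ disjoint from the image. We may assume that $|w_r-a_r|\ge\delta>0$ on the part $Y$ of the component above $D$, for suitable constants $a_r$.

The function $h=\prod_r(w_r-a_r)^{-1}$ is bounded and nonzero on $Y$, and tends to $0$ as $|w|\to\infty$. Let $g(z)$ be the reciprocal of the Blaschke factor of $D$ that vanishes at $z'$. It is bounded on $Y$, and the maximum principle gives $|hg^N|\le\sup|h|$ for every $N$. This is impossible, since $|g|>1$ inside $D$.
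\end{proof}

\begin{lemma}\label{lem:branches}
For every algebraic arc, $x(t)$ is not constant. If $\nu$ is not a constant in $\Z+\frac12$, then the number of distinct values of $e^{2w}$ at the points of $Z$ above $z$ is unbounded as $z$ ranges over $S$.
\end{lemma}

\begin{proof}
Suppose $x(t)=x_0$. Then $\nu$ is not constant, and by \eqref{rank} the analytic function $\nu\mapsto\theta_\nu(x_0)+\frac12\pi$ is algebraic on $(0,\infty)$. But it is positive and tends to zero faster than any power of $\nu$ \cite[Eqs.~10.19.1 and 10.19.2]{DLMF}. This proves the first assertion.

For the second we distinguish three cases. A nonconstant regular function on $S$ is a finite covering outside a finite set. So in the first two cases it is enough to show that $x^2$ has infinitely many branches as a function of $\kappa$, or of $\nu$.

\emph{Case 1: $\nu$ is constant.} Since $\cos\pi\nu\neq0$, the function $H_\nu^{(1)}$ has a zero on the Riemann surface of the logarithm, by \cite[\S10.11]{DLMF} and Hankel's expansions. This zero is simple and is not a zero of $H^{(2)}_\nu$. A circuit around it changes $\theta_\nu=(2i)^{-1}\ln(H^{(1)}_\nu/H^{(2)}_\nu)$ by $\pm\pi$. As $\theta_\nu'$ never vanishes, the inverse function can be continued along the image of any such path. Hence $j(\nu,\kappa)$ continues to $j(\nu,\kappa+m)$ for every positive integer $m$.

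\emph{Case 2: $\nu$ is not constant, and $\kappa$ or $\kappa+\nu$ is a constant integer $m$.} Then $x$ is a zero of $J_\mu$, with $\mu=\nu$ or $\mu=-\nu$ respectively. So $X=\frac14x^2$ lies on the curve
\[
\sum_{s=0}^\infty\frac{(-X)^s}{s!\,\Gamma(\mu+s+1)}=0 .
\]
For $\mu<0$ the zero in question is $j(-\mu,m+\mu)$, which tends to $0$ as $\mu$ decreases to $-m$. At each point $(\mu,X)=(-k,0)$, $k\ge1$, the curve is smooth, and $\mu+k$ is asymptotic to a nonzero multiple of $X^k$. Thus $k$ small roots $X$ are permuted cyclically around $\mu=-k$.

By Hurwitz's theorem \cite[\S15.27]{Wa}, for $-k-1<\mu<-k$ exactly $k$ roots $X$ are not positive. They are simple, and so they vary analytically on this interval. Near $\mu=-k$ at least one of the $k$ small roots is among them; for $k=1$ this is because $X\sim\mu+1$. Near $\mu=-k-1$ at most one of the $k+1$ small roots is positive, so all $k$ nonpositive roots are small. Hence the component of the curve through $(-k,0)$ also passes through $(-k-1,0)$. By induction it has at least $k$ branches for every $k\ge m$.

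\emph{Case 3: all other arcs.} We have
\begin{equation}\label{frob}
\sin\pi\nu\;\mathscr C(\nu,\kappa;x)=\sin\pi(\kappa+\nu)\,J_\nu(x)-\sin\pi\kappa\,J_{-\nu}(x).
\end{equation}
If $w$ and $w+k\pi i$ are both zeros of $U(z,\cdot)$, where $k\neq0$, then $U(z,\cdot)$ and its translate are proportional. By \eqref{frob}, either $\nu(z)$ is rational or one of the two sines on the right vanishes. This happens for only countably many $z$. Hence, if the lemma fails, the fibers of $Z$ have bounded cardinality. Let $d$ be the maximum, and let $G\subset S$ be the open set where it is attained.

The error bounds for Hankel's expansions \cite[\S10.17(iv)]{DLMF} give
\[
|H_\nu^{(1)}(x)/H^{(2)}_\nu(x)|\le Ce^{\pi|\nu|-2|x|}
\]
when $\arg x=\frac12\pi$ and $|x|\ge C(1+|\nu|^2)$. So by \eqref{cyl}, with a larger constant, $U(z,\cdot)$ has no zeros on the ray
\begin{equation}\label{ray}
w=\tfrac12\pi i+s,\qquad s\ge\ln\{C(1+|\nu|^2+|\kappa|)\}.
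\end{equation}

We claim that $G=S$. Near any point of $S$ choose $a$ such that $|w-a|$ is bounded below on $Z$. On $G$ let $h(z)$ be the product of the numbers $(w-a)^{-1}$ over the fiber, and put $h=0$ off $G$. As $z$ approaches the boundary of $G$, some point of the fiber tends to infinity, because $Z$ is closed and its sheets cannot merge. Thus $h$ is continuous, and by Rad\'o's theorem \cite[Thm.~12.14]{Ru} it is holomorphic. It follows that $S\setminus G$ is discrete. At a point of $S\setminus G$ the bounded branches of $(w-a)^{-1}$ have Puiseux expansions, and one of them tends to zero. Then $w$ takes all large values nearby, contrary to \eqref{ray}. This proves the claim.

So $Z$ is a finite unramified covering of $S$, and hence is a compact Riemann surface with finitely many punctures. Near a puncture take a coordinate $\tau$ with $|\tau|>r_0$. By \eqref{ray} there is a constant $C$ such that, for large $r$,
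\[
h_r=\Re\big\{(C\ln r+\tfrac12\pi i-w)^{1/4}\big\}
\]
is positive and harmonic for $r_0<|\tau|<r$, and is comparable with the modulus of the fourth root. Its mean over a circle is a positive affine function of $\ln|\tau|$, and is $\mathcal O(\ln^{1/4}r)$ at $|\tau|=2r_0$. The mean at $|\tau|=\frac12r$ is therefore $\mathcal O(\ln^{5/4}r)$. Harnack's inequality now gives $w=\mathcal O(\ln^5|\tau|)$. So every puncture is a removable singularity, and $w$ is constant. This contradicts the first assertion.
\end{proof}

\section{Algebraic independence of the zeros}\label{sec5}

We use the following case of the Ax--Schanuel theorem of Binyamini, Kiro, Kozma and Pila. When $n'=0$ it is the theorem of Ax \cite{Ax}.

\begin{theorem}[{\cite[Thm.~1.4]{BKKP}}]\label{thm:AS}
Let $K$ be a differential field with constants $\C$, and let $\ell+n'\ge1$. Let $x_1,\ldots,x_{n'}\in K\setminus\C$, and let $W_r$ be a fundamental matrix over $K$ for Bessel's equation in the variable $x_r$, of constant order $\nu_r\in\C\setminus(\Z+\frac12)$. Let $\tau_1,\ldots,\tau_\ell\in K$ be linearly independent over $\Q$ modulo $\C$, with exponentials $e^{\tau_1},\ldots,e^{\tau_\ell}\in K$. Suppose there is no pair $r\neq r'$ for which both $x_r=\pm x_{r'}$ and one of $\nu_r\pm\nu_{r'}$ is an integer. Then the field generated over $\C$ by all the $\tau$, $e^\tau$, $x_r$ and entries of $W_r$ has transcendence degree at least $\ell+3n'+1$.
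\end{theorem}

In that theorem the orders are constants of the differential field. Our next result has no such restriction. The order $\frac12$ has to be excluded, since $j(\frac12,\kappa)=\pi\kappa$.

\begin{theorem}\label{thm:AL}
Let $(\nu_r(t),\kappa_r(t))$, $r=1,\ldots,n$, be distinct algebraic arcs on a common interval, with no $\nu_r$ identically equal to $\frac12$. Then the functions $x_r(t)=j(\nu_r(t),\kappa_r(t))$ are algebraically independent over $\C(t)$.
\end{theorem}

\begin{proof}
Suppose not. On passing to a subfamily, we may assume that the $x_r$ are dependent but that every proper subfamily is independent. Call the index $r$ \emph{elementary} if $\nu_r$ is a constant in $\Z+\frac12$. For such an index
\begin{equation}\label{elem}
H^{(1)}_{\nu_r}(x)/H^{(2)}_{\nu_r}(x)=e^{2ix}R_r(x),
\end{equation}
where $R_r$ is a rational function with $\nu_r-\frac12\ge1$ simple zeros, whose negatives are its poles \cite[\S10.49(i)]{DLMF}.

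\emph{Step 1: the case where every index is elementary.} By \eqref{rank},
\[
\tau_r:=\ln R_r(x_r)=2\pi i(\kappa_r-\tfrac12)-2ix_r .
\]
All the $\tau_r$ and $e^{\tau_r}$ are algebraic over $\C(t,x_1,\ldots,x_n)$, which has transcendence degree $n$. By Ax's theorem $\sum c_r\tau_r$ is constant for some integers $c_r$, not all zero. Thus $\prod R_r(x_r)^{c_r}$ is constant, and $g=\sum c_rx_r$ is algebraic over $\C(t)$. By minimality no $c_r$ is zero. Also $n\ge2$, since $x_1$ is not constant.

Substitute $x_n=(g-\sum_{r<n}c_rx_r)/c_n$ in the product, and recall that $t,x_1,\ldots,x_{n-1}$ are independent. The zeros and poles of $R_1(x_1)$ must be cancelled by $R_n(x_n)$, and this forces $n=2$ and $g$ constant. The affine map $x_1\mapsto x_2$ then carries the set of zeros and poles of $R_1$ onto that of $R_2$. Comparing their numbers, multiplicities and centroids gives $\nu_1=\nu_2$, $|c_1|=|c_2|$ and $g=0$. Since $x_1,x_2>0$ we get $x_1=x_2$, and hence $\kappa_1=\kappa_2$. This is a contradiction.

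\emph{Step 2: many branches above one disk.} From now on the index $1$ is not elementary. Take a curve $S$ as in Section \ref{sec4} which serves for all the arcs, and let $U_r$ be the corresponding functions. By minimality there is a polynomial $P(z,X_1,\ldots,X_n)$, with coefficients regular on $S$, such that along the arc
\begin{equation}\label{rel}
P(z,x_1^2,\ldots,x_n^2)=0,\qquad \frac{\partial P}{\partial X_1}(z,x_1^2,\ldots,x_n^2)\not\equiv0 .
\end{equation}
Minimality also shows that one of the following holds:
\begin{itemize}
\item[(a)] the functions $x_r$ are distinct;
\item[(b)] $n=2$ and $x_1=x_2$.
\end{itemize}
In case (b) we take $P=X_1-X_2$. In this case $\nu_1^2\not\equiv\nu_2^2$, because the arcs are distinct.

Let $Y$ be the component of $\{U_r(z,w_r)=0\text{ for all }r\}$ that contains the arc. With $x_r=e^{w_r}$, the relation $P=0$ holds on all of $Y$. Call a point of $Y$ \emph{good} if $\partial P/\partial X_1\ne0$ there and, in case (a), the numbers $x_r^2$ are distinct. The remaining points form a discrete set.

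We claim that for every open disk $D\subset S$ and every $d$, some $z\in D$ has $d$ good points above it with distinct values of $x_1^2$. Let $Z$ be the curve of Section \ref{sec4} for the first arc. Lemma \ref{lem:branches} gives $d$ points of one fiber of $Z$ with distinct values of $x_1^2$. Apply Lemma \ref{lem:julia} to the component of the $d$-fold fiber product through these points. It shows that the fiber may be taken above a point of $D$. By Lemma \ref{lem:julia} with $\Sigma=Z$, the good points of $Y$ project onto an open dense subset of $Z$. So after a small displacement of $z$, all $d$ points lift to good points, as claimed.

\emph{Step 3: choice of the disk.} In this step we drop the index $r$. Every $w$ can be written as $\ln x+k\pi i$ with $|\arg x|\le\frac12\pi$ and $k\in\Z$. By \eqref{frob} and \cite[\S10.11]{DLMF}, $U(z,w)$ is a nonzero multiple of $b_+H^{(1)}_\nu(x)+b_-H_\nu^{(2)}(x)$, where
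\begin{equation}\label{bpm}
b_\pm=\begin{cases}\gamma\sin\pi(\kappa+\nu)-e^{\pm\pi i\nu}\sin\pi\kappa,\quad \gamma=e^{2\pi ik\nu}&(\nu\notin\Z),\\
e^{\mp\pi i\kappa}+2ik\sin\pi\kappa&(\nu\in\Z).\end{cases}
\end{equation}
We choose a small disk $D$ on whose closure $|b_+/b_-|$ is bounded above and below, uniformly in $k\in\Z$. There are three possibilities.
\begin{itemize}
\item If $\nu$ is a constant integer, we require $\sin\pi\kappa\ne0$ and $\Re\cot\pi\kappa\ne0$.
\item If $\nu$ is any other constant, then $|\gamma|=1$, and we require $|\sin\pi(\kappa+\nu)|\ne|\sin\pi\kappa|$.
\item If $\nu$ is not constant, we require $\Im\nu\neq0$. If one of the two sines vanishes identically, nothing more is needed. Otherwise we require both to be nonzero. Then $b_+/b_-$ tends uniformly to $1$ or to $e^{2\pi i\nu}$ as $k\to\pm\infty$. For each of the finitely many remaining $k$, neither $b_+$ nor $b_-$ vanishes identically, since on the real arc the sines are real and $e^{\pi i\nu(2k\mp1)}$ is not identically real. We shrink $D$ to avoid their zeros.
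\end{itemize}
By successive shrinking, one disk serves for all $r$. Hankel's expansions now give a constant $C_0$ such that $|\Im x|\le C_0$ at every zero above $D$, on every sheet.

\emph{Step 4: a continuous family of relations.} For each index we introduce three \emph{real} parameters $(k,l,m)$. We replace $\gamma$ in \eqref{bpm} by $e^{2\pi i(k\nu+l)}$, and consider the equation
\begin{equation}\label{E}
b_+e^{-2\pi im}H^{(1)}_\nu(x)+b_-H^{(2)}_\nu(x)=0\qquad(x\neq0,\ |\arg x|<\pi).
\end{equation}
Its two coefficients never vanish together. For integer parameters it is the equation of Step 3. We impose one of the following two sets of conditions, omitting those that involve $l$ if $\nu$ is a constant integer:
\begin{itemize}
\item[(I)] $|x|<C_0+2$, $m=0$ and $|\Im\Lambda|<2\pi$, where $\Lambda=2\nu\ln x+2\pi i(k\nu+l)$;
\item[(II)] $\Re x>1$, $|\Im x|<C_0+1$, $|\Re x-\pi m|<\pi$ and $|\Re(k\nu+l)|<1$.
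\end{itemize}
Every zero of Step 3 satisfies (I) or (II) for suitable integers $l$ and $m$. For fixed parameters both conditions are open in $(z,x)$.

Under either condition, \eqref{E} is definable in $\RGe$. In case (I) with $\nu\notin\Z$ it reads
\[
e^{\Lambda}\sin\pi(\kappa+\nu)\,x^{-\nu}J_\nu(x)=\sin\pi\kappa\;x^{\nu}J_{-\nu}(x),
\]
where $x^{\mp\nu}J_{\pm\nu}(x)$ are entire and $\Im\Lambda$ is bounded. For integer $\nu$ it involves only $k$, $1/x$, $\ln x$ and restricted analytic functions. In case (II) we use Lemma \ref{lem:complex}, noting that the exponents in $e^{2ix-2\pi im}$ and in $\gamma$ have bounded imaginary parts.

Let $p\in\R^{3n}$ denote the parameters for all the indices. Let $E$ be the set of triples $(z,x,p)$, with $z\in D$ and $x\in\C^n$, that satisfy the following. For each index, \eqref{E} holds together with (I) or (II). Moreover $P=0$ and $\partial P/\partial X_1\ne0$ at $(z,x_1^2,\ldots,x_n^2)$, and in case (a) the $x_r^2$ are distinct.

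Let $E'$ consist of those $(z,x,p)\in E$ with the following property. For every $\eta>0$, and all $z'\ne z$ sufficiently near $z$, there is a point $(z',x',p)\in E$ with $0<|x'_r-x_r|<\eta$ for all $r$. The set $E'$ is definable. No $x_r$ is constant on $Y$,by Lemma \ref{lem:branches}. Hence each good point of $Y$ above $D$ gives a point of $E'$ with the same $z$ and the same $x_r^2$.

By Step 2, the number of values that $x_1$ takes on $E'$ above a point $z$ is unbounded. By o-minimality it is infinite for some $z_*\in D$. So there is a continuous definable path $s\mapsto(z_*,x(s),p(s))\in E'$, $0\le s\le1$, on which $x_1(s)$ is injective.

The roots of \eqref{E} are simple. They therefore define holomorphic functions $x_r(z,p)$ near $(z_*,p(0))$, with $x_r(z_*,p(s))=x_r(s)$ for small $s$. By the definition of $E'$ and the identity theorem,
\begin{equation}\label{family}
P\big(z,x_1(z,p(s))^2,\ldots,x_n(z,p(s))^2\big)=0
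\end{equation}
for all small $s$ and all $z$ in a fixed neighborhood of $z_*$. Also, no $x_r(z,p(0))$ is constant in $z$. The point of \eqref{family} is that the orders $\nu_r(z)$ do not depend on $s$.

\emph{Step 5: transcendence degrees.} Put $N=3n$, and choose $z_1,\ldots,z_N$ so near $z_*$ that the inequations in the definition of $E$ persist at $(z_q,p(0))$. Let $K$ be the differential field of definable germs at $s=0^+$, and let $x_{r,q}=x_r(z_q,p(s))\in K$. By avoiding countably many points at each choice, we can arrange that:
\begin{itemize}
\item[(i)] $x_{1,q}$ is not constant;
\item[(ii)] $x_{r,q}^2\ne x_{r',q'}^2$ whenever $q\ne q'$;
\item[(iii)] in case (b), $\nu_1(z_q)^2\ne\nu_2(z_q)^2$, and each of $\nu_1(z_q)\pm\nu_2(z_q)$ is an integer only if it is so identically.
\end{itemize}
For (i), note that $x_1(z,p(s))-x_1(z,p(0))$ is a nonzero holomorphic function of $z$ for each $s$ in a sequence tending to $0$. For (ii) it is enough to compare the values at $s=0$.

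Consider the $\Q$-vector space spanned, modulo $\C$, by the germs
\[
2\pi im_r,\qquad 2\pi i\{k_r\nu_r(z_q)+l_r\},\qquad 2ix_{r,q}\quad(r\text{ elementary}).
\]
Select from these a basis $\tau_1,\ldots,\tau_\ell$, taking as many as possible from the first two kinds, and let $F=\C(p,\tau,e^\tau)\subset K$. A basis element of the first two kinds lies in $\C(p)$. For one of the third kind, \eqref{elem} and \eqref{E} show that $e^{\tau}$ is algebraic over the field generated by $\tau$, $p$ and the exponentials of the first two kinds. So each basis element adds at most one to the transcendence degree, and
\begin{equation}\label{tdF}
\operatorname{td}_\C F\le3n+\ell .
\end{equation}
The coefficients of all the equations \eqref{E} are algebraic over $F$, and so are all $x_{r,q}$ with $r$ elementary.

Let $n'$ be the number of nonconstant $x_{r,q}$ with $r$ not elementary. Their orders are not in $\Z+\frac12$, since a nonconstant $\nu_r$ is nonreal on $D$. Let $W_{r,q}$ be the corresponding fundamental matrices, formed from the Hankel functions and their derivatives. By \eqref{family} and $\partial P/\partial X_1\ne0$, each $x_{1,q}$ is algebraic over the field generated by $x_{2,q},\ldots,x_{n,q}$. Thus the $n'$ germs add at most $n'-N$ to \eqref{tdF}. Each $W_{r,q}$ then adds at most $2$, because its four entries satisfy both \eqref{E} and the Wronskian relation. The total is at most
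\[
(3n+\ell)+(n'-N)+2n'=\ell+3n' .
\]
In view of (ii) and (iii), this contradicts Theorem \ref{thm:AS}, unless we are in case (b) and one of $\nu_1\pm\nu_2$ is identically an integer.

In that remaining case we use only the $N$ matrices $W=W_{1,q}$. Here $x_{2,q}=\pm x_{1,q}$. By the recurrence relations \cite[\S10.6]{DLMF}, the solutions of order $\nu_2(z_q)$ are the functions $f_0v+f_1v'$, where $v$ runs over the solutions of order $\nu_1(z_q)$, and $f_0,f_1$ are fixed polynomials in $1/x$. We have $f_1\ne0$. Otherwise the two equations would have the same ratios of solutions, hence the same Schwarzian derivative, contrary to (iii). The two equations \eqref{E} thus take the form
\[
(1,\ 0)\,W\mathbf c_1=0,\qquad(f_0,\ f_1)\,W\mathbf c_2=0,
\]
with nonzero vectors $\mathbf c_1,\mathbf c_2$ algebraic over $F$. These vectors are independent, because $W$ is invertible. So in suitable bases $W$ is antidiagonal with known determinant, and it adds at most $1$. The total is at most $(3n+\ell)+N+N=\ell+3N$. This again contradicts Theorem \ref{thm:AS}.
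\end{proof}

\section{Counting relations among the zeros}\label{sec6}

Let $\alpha\ge\frac12$ and $\beta\ge0$, and let $\mathcal J$ be the set of all zeros $j_{\nu,m}$ with
\[
\nu=\alpha a+\beta\ne\tfrac12,\qquad a=0,1,2,\ldots,\qquad m=1,2,3,\ldots.
\]
Adapting \cite{BKKP}, we call a nonempty subvariety of $\C^n$ \emph{special} if it is defined by equations of the forms $X_r=X_{r'}$ and $X_r=c$ with $c\in\mathcal J$. Its \emph{height} is the largest of $1$ and its constant coordinates. The special subvarieties of dimension zero are the points of $\mathcal J^n$, and those of positive dimension are the trivial families of such points.

We use the theorem of Pila and Wilkie \cite{PW} in the following form. Given a family of sets definable in an o-minimal structure and $\epsilon>0$, there is a constant $C$ such that each member of the family has at most $CT^\epsilon$ integer points of size at most $T$ that lie on no connected semialgebraic subset of it of positive dimension.

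Our main result can now be stated.

\begin{theorem}\label{thm:count}
Let $\epsilon>0$, $H\ge1$, $\alpha\ge\frac12$ and $\beta\ge0$.
\begin{enumerate}
\item[(i)] Let $V\subset\C^n$ be defined by polynomials of degree at most $d$. Then the number of maximal special subvarieties of $V$ of height at most $H$ is at most $C(n,d,\epsilon)H^\epsilon$.
\item[(ii)] The number of solutions of $j_{\alpha a+\beta,m}=j_{\alpha a'+\beta,m'}\le H$ in integers $a,a'\ge0$ and $m,m'\ge1$, with $(a,m)\ne(a',m')$, is at most $C(\epsilon)H^\epsilon$.
\end{enumerate}
The constants do not depend on $\alpha$, $\beta$ or the coefficients of the polynomials.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:def} the sets
\[
\mathcal X=\big\{(a_r,\kappa_r)_{r=1}^n\in\R^{2n}:\ a_r\ge0,\ \kappa_r\ge1,\ \big(j(\alpha a_r+\beta,\kappa_r)\big)_{r=1}^n\in V\big\}
\]
form a definable family as $\alpha$, $\beta$ and $V$ vary. Since $j_{\nu,m}>\max(\nu,m)$, a tuple of zeros at most $H$ lying in $V$ comes from an integer point of $\mathcal X$ of size at most $2H$. Suppose this point lies on a connected semialgebraic subset of $\mathcal X$ of positive dimension. By curve selection \cite[Prop.~8.1.13]{BCR} there is then a nonconstant analytic algebraic path $(a_r(t),\kappa_r(t))$ in $\mathcal X$ that starts at the point. Put $\nu_r(t)=\alpha a_r(t)+\beta$.

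(i) Let the tuple be in $\mathcal J^n$. No $\nu_r(t)$ is identically $\frac12$, since its initial value is not. By Theorem \ref{thm:AL}, the distinct nonconstant pairs $(\nu_r,\kappa_r)$ give algebraically independent coordinates. The other coordinates keep their initial values, which are in $\mathcal J$. So the Zariski closure of the image of the path is a special subvariety of $V$, of positive dimension, through the tuple. The Pila--Wilkie theorem now shows that $V$ has at most $C(n,d,\epsilon)H^\epsilon$ maximal special subvarieties of dimension zero and height at most $H$.

A general special subvariety is determined by its shape and by the vector $c$ of its constant coordinates. The shape consists of the set of constant coordinates and a partition of the others, and the number of shapes depends only on $n$. For a given shape, the vectors $c$ for which the subvariety lies in $V$ form a variety $V'$, defined by polynomials of degree at most $d$. If the subvariety is maximal in $V$, then $\{c\}$ is a maximal special subvariety of $V'$. We apply the preceding bound to each $V'$.

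(ii) Take $V=\{X_1=X_2\}$, and suppose a path as above starts at one of the solutions. The two pairs $(\nu_r(t),\kappa_r(t))$ are distinct, and $x_1(t)=x_2(t)$. If one pair were constant, then so would the other be, by Lemma \ref{lem:branches}. Hence both are algebraic arcs. By Theorem \ref{thm:AL} one of the orders is identically $\frac12$, so that $x_1=x_2$ is algebraic in $t$. By the same theorem with $n=1$, the other order is also $\frac12$. But then $\kappa_1=\kappa_2$, a contradiction. So no such path exists, and the Pila--Wilkie theorem applies to every solution.
\end{proof}

If $\alpha>H$, then only the order $\beta$ contributes, and (i) gives the bound of \cite[Thm.~1.2]{BKKP} for positive zeros, uniformly in the order.

\begin{corollary}\label{cor}
Let $Q$ be a complex polynomial of degree at most $d$ in $n$ variables. The number of $n$-tuples of distinct elements of $\mathcal J\cap(0,H]$ at which $Q$ vanishes, but none of its first partial derivatives does, is at most $C(n,d,\epsilon)H^\epsilon$.
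\end{corollary}

\begin{proof}
A special subvariety of positive dimension through a point with distinct coordinates contains a line through that point parallel to a coordinate axis. If $Q$ vanishes on this line, then so does one of its partial derivatives. So each of the tuples is a maximal special subvariety of $\{Q=0\}$.
\end{proof}

\subsection{Examples}

For the unit disk take $\alpha=1$ and $\beta=0$. Let $c_1,\ldots,c_n$ be nonzero and $c_0$ arbitrary. By Corollary \ref{cor}, the equation $\sum c_r\lambda_r=c_0$ has $\mathcal O(H^\epsilon)$ solutions in distinct Dirichlet eigenvalues $\lambda_r\le H^2$, uniformly in the coefficients. The same is true with the frequencies $\lambda_r^{1/2}$ in place of the eigenvalues.

In a solution of \eqref{four}, either the four eigenvalues are distinct, or the equation reduces to $2\lambda=\lambda'+\lambda''$ with three distinct eigenvalues. This gives the bound stated in the introduction. Equivalently, the first $N$ distinct eigenvalues of the disk give
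\[
2N^2-N+\mathcal O(N^\epsilon)
\]
solutions of $\lambda_1+\lambda_2=\lambda_3+\lambda_4$, of which $2N^2-N$ are trivial.

For the unit ball in $\R^k$ take $\alpha=1$ and $\beta=\frac12k-1$. The same conclusions hold, provided that for $k=3$ the radial eigenvalues $(m\pi)^2$ are omitted.

Finally, a circular sector of unit radius and angle $\omega\le2\pi$ has the Dirichlet eigenvalues $j^2_{a\pi/\omega,m}$ with $a,m\ge1$. Theorem \ref{thm:count}(ii), with $\alpha=\beta=\pi/\omega$, shows that at most $C(\epsilon)H^\epsilon$ of those up to $H^2$ are multiple, whatever the angle. In this sense Bourget's hypothesis holds for every progression of real orders with $\alpha\ge\frac12$, apart from a very sparse set of exceptions.

\end{document}
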